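\documentclass[11pt, reqno]{amsart}
\usepackage[a4paper,top=32mm,bottom=32mm,left=25mm,right=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\title[Random permutation representations of towers]{Uniform Permutation Representations of Towers of Surfaces: Large $N$ Expansions, Poisson Statistics, and Strong Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\sgn}{sgn}
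\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\dep}{dp}
\DeclareMathOperator{\reg}{reg}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\begin{abstract}
Let $\Gamma$ be the fundamental group of a space built from a graph by successively gluing surfaces of positive genus along arbitrary essential loops, and let $\phi_N\colon\Gamma\to S_N$ be a uniformly random homomorphism. We obtain large $N$ expansions for $|\Hom(\Gamma,S_N)|$ and for the multi-trace statistics of $\phi_N$. We deduce that the cycle counts are asymptotically independent Poisson variables, and that $\phi_N$ converges strongly to the regular representation in every nontrivial stable irreducible representation of $S_N$. This extends theorems of Magee--Puder and Magee--Puder--van Handel on surface groups, and it covers every one-relator group with relator $[a,b]w$, where $w$ is a nontrivial word in other letters. For surfaces of genus zero the conclusions can fail, even for a limit group.
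\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A uniformly random homomorphism $\phi_N$ from a finitely generated group $\Gamma$ to the symmetric group $S_N$ is the canonical model of a random $N$-sheeted covering space. One would like to know how many homomorphisms there are, how the short cycles of $\phi_N(\gamma)$ are distributed, and whether $\phi_N$ \emph{converges strongly}. The last property means that the operator norm of each $x\in\C[\Gamma]$, acting on the vectors of $\C^N$ with zero sum, converges in probability to its norm on $\ell^2(\Gamma)$. It implies that a typical cover has an asymptotically optimal spectral gap.

For free groups the cycle statistics were found by Nica \cite{Nic94}, see also \cite{LP10}, and strong convergence was proved by Bordenave and Collins \cite{BC19}. Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV26} later gave a proof by polynomial inequalities in the variable $1/N$.

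Relations make the problem harder, because the generators are then conditioned on an event of factorially small probability. Homomorphisms of Fuchsian groups and of some special one-relator groups were counted in \cite{LiS04,MSP07}. For closed orientable surface groups, Magee and Puder \cite{MP23} obtained the $1/N$ expansion of the expected number of fixed points, joint statistics were studied in \cite{PZ24,Mao23}, and Magee, Puder and van Handel \cite{MPvH25} proved strong convergence. Barbieri and Jezernik \cite{BJ26} proved it for free products of finite groups. Louder and Magee \cite{LM25} showed that every limit group has \emph{some} strongly convergent permutation representations, but their construction is far from uniform.

It has remained open for which other groups the uniform model behaves in this way. To our knowledge, surface groups are the only one-ended nonamenable groups for which its strong convergence appears in the literature. The question is raised for a one-relator group in van Handel's survey \cite{vH25}. Cassidy \cite[Section 1.2]{Cas26} identifies three obstacles to extending even the fixed point asymptotics to other relators: one has to find suitable representative words, truncate a sum over all characters of $S_N$, and estimate $|\Hom(\Gamma,S_N)|$.

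In this paper we solve the problem for the groups obtained from a nontrivial free group by finitely many extensions
\[
G\ \longmapsto\ \langle G,a,b\mid aba^{\pm1}b^{-1}w\rangle,\qquad w\in G\setminus\{1\}.
\]
We call them \emph{towers}. They arise by gluing surfaces of positive genus, one after another, along arbitrary essential loops. No small cancellation or genericity condition is imposed, and the elements $w$ may be proper powers or be repeated. Examples are
\[
\langle a,b,x_1,\dots,x_n\mid [a,b]\,w(x_1,\dots,x_n)\rangle
\quad\text{and}\quad
\langle a_i,b_i\mid [a_1,b_1]=[a_2,b_2]=[a_3,b_3]\rangle .
\]
For a tower with generating set $\cS$ and $m$ relators, we prove three results.
\begin{enumerate}
\item We have $|\Hom(\Gamma,S_N)|=(2^\beta+O(1/N))\,(N!)^{|\cS|-m}$ for an explicit integer $\beta$. This count and all multi-trace statistics have expansions to every order in $1/N$ (Theorem \ref{thm:multi}).
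\item Generators of pairwise nonconjugate maximal cyclic subgroups have the same limiting joint cycle statistics as independent uniform permutations (Theorem \ref{thm:poisson}).
\item The homomorphism $\phi_N$ converges strongly, in the standard representation and in every other nontrivial stable irreducible representation of $S_N$ (Theorem \ref{thm:strong}).
\end{enumerate}
The genus assumption cannot be removed. Theorem \ref{thm:planar} gives a limit group, obtained by gluing a planar surface, for which all three statements fail. We do not treat general one-relator groups, and the example $a^2b^2=ba$ of \cite{vH25} is not a tower.

The proof addresses the three obstacles as follows.
\begin{enumerate}
\item We bound the contribution of the small representations by Euler characteristics of $2$-complexes, following the integration scheme of \cite{Cas26}. In place of shortest words we use words that avoid a spanning forest of a dual graph.
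\item We obtain the truncation and the count together, by induction on $m$. At each stage, polynomial interpolation gives bounds on high moments of traces, and these bounds allow the next relator to be truncated.
\end{enumerate}
The interpolation is the polynomial method of \cite{CGTV26}. It was adapted to approximately rational statistics in \cite{MPvH25}, and to products of traces of the classical ensembles in \cite{CN26}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} contains the definitions and the known tools. Section \ref{sec:diagrams} estimates mixed moments of traces and stable characters of the relators under the product measure. Section \ref{sec:expansion} passes to the uniform measure on $\Hom(\Gamma,S_N)$, first for products of traces and then for smooth test functions. Section \ref{sec:applications} gives the applications and the counterexample in genus zero.

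\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and representation-theoretic preliminaries}
We write $[N]=\{1,\dots,N\}$ and $(N)_k=N(N-1)\cdots(N-k+1)$. The set of $k$-tuples of distinct elements of $[N]$ is $[N]_k$. Permutations act on the right, and $\fix\sigma$ and $\cyc\sigma$ are the numbers of fixed points and of cycles of $\sigma$. For $\pi\in S_k$ we put $|\pi|=k-\cyc\pi$. The Euler characteristic is denoted by $\eu$. The regular representation of a group is $\reg$, and its canonical trace is $\tau$.

The constants $C,c>0$ may change between occurrences and, unless stated otherwise, depend only on the presentation of $\Gamma$. Constants in $O(\cdot)$ may depend on everything except $N$.

For $\lambda\vdash N$, let $(\rho_\lambda,V_\lambda)$ be the irreducible representation, with character $\chi_\lambda$ and dimension $d_\lambda$. The \emph{depth} of $\lambda$ is $\dep\lambda=N-\max(\lambda_1,\lambda_1')$. The number $p(n)$ of partitions of $n$ is at most $e^{3\sqrt n}$.

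For $\mu\vdash k$ and $N\ge2k$, put $\mu[N]=(N-k,\mu)$. The representations $V_{\mu[N]}$ are called \emph{stable}. We use two classical facts, see \cite[Chapter I]{Mac95}.
\begin{itemize}
\item The character $\chi_{\mu[N]}(\sigma)$ is a linear combination of products $\prod_i\fix(\sigma^{t_i})$ with $t_i\ge1$ and $\sum t_i\le k$, with coefficients independent of $N$.
\item The $S_N\times S_k$-module $\cV_k=\ell^2([N]_k)$ contains $V_\lambda$ exactly when $\lambda_1\ge N-k$. Its part with $\lambda_1=N-k$ is $\bigoplus_{\mu\vdash k}V_{\mu[N]}\otimes V_\mu$.
\end{itemize}
Define the class functions
\[
\Theta_k=\sum_{\lambda_1=N-k}d_\lambda\chi_\lambda,\qquad W_k=\sum_{l=0}^k\Theta_l .
\]
Then $|W_k|\le(\dim\cV_k)^2\le N^{2k}$. For $N>2k+1$ we have
\begin{equation}\label{eq:delta}
N!\,1_{\{\sigma=1\}}=(1+\sgn\sigma)W_k(\sigma)+\sum_{\dep\lambda>k}d_\lambda\chi_\lambda(\sigma).
\end{equation}

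\subsection{Definitions and examples of towers}

\begin{definition}
Let $\Gamma_0$ be the free group on a finite nonempty set $\cS_0$. For $1\le j\le m$, put $\cS_j=\cS_{j-1}\sqcup\{a_j,b_j\}$ and
\[
\Gamma_j=\langle \cS_j\mid R_1,\dots,R_j\rangle,\qquad R_j=u_jw_j,\qquad u_j=a_jb_ja_j^{\epsilon_j}b_j^{-1}.
\]
Here $\epsilon_j=\pm1$, and $w_j$ is a word in $\cS_{j-1}^{\pm1}$ that is nontrivial in $\Gamma_{j-1}$. We call $\Gamma=\Gamma_m$, with generating set $\cS=\cS_m$, a \emph{tower of height $m$}.
\end{definition}

The group $\Gamma_j$ is the amalgam of $\Gamma_{j-1}$ and the free group $F(a_j,b_j)$ over an infinite cyclic group that is malnormal in the second factor. Hence both factors embed, and $\Gamma$ is torsion-free and hyperbolic \cite{BF92,KM98}. In particular, the centralizer of a nontrivial element is the unique maximal cyclic subgroup containing it, and it is malnormal.

\begin{remark}\label{rem:geometric}
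Free products of towers are towers, and so are the groups of closed surfaces with $\eu<0$. Suppose that a compact connected surface with boundary contains a one-holed torus or Klein bottle. Attach its boundary circles along essential loops in a disjoint union of spaces whose groups are towers. By van Kampen's theorem, this takes a free product of some of these groups and a free group, and then adds letters $a,b$ with one relation $aba^{\pm1}b^{-1}w$. The element $w$ is nontrivial by the normal form in free products. So the result is again a tower.
\end{remark}

Let $X$ be the presentation complex of $\Gamma$. The cover of $X$ associated with a right $\Gamma$-set has a vertex for each point $v$, an edge from $v$ to $vs$ for each $s\in\cS$, and a face reading $R_j$ from each vertex. Faces reading $R_j$, and edges labelled $a_j$ or $b_j$, have \emph{level} $j$. The other edges have level $0$. A \emph{side} of a face is one letter of its boundary path, and its \emph{type} records $j$ and the position of that letter in $R_j$.

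An edge of level $j\ge1$ carries exactly two sides of faces of level $j$, and no side of a lower face. The \emph{dual graph} $\cD_j$ has the faces of level $j$ as vertices and the edges of level $j$ as edges. It is $4$-regular.

\begin{lemma}\label{lem:dual}
The graph $\cD_j$ is the Schreier graph of the action of $F(a_j,b_j)$ on the vertices, with respect to a fixed free basis.
\end{lemma}

\begin{proof}
Drop the index $j$. Put $g=ab$ if $\epsilon=1$, and $g=aba^{-1}$ if $\epsilon=-1$. The third side of the face at $v$ shares an edge with the first side of the face at $vg$. Its fourth side shares an edge with the second side of the face at $vua^{-1}$. Since $ua^{-1}=ga^\epsilon g^{-1}$, the elements $g$ and $ua^{-1}$ form a basis.
\end{proof}

We write $\E$ for the expectation over independent uniform permutations indexed by $\cS$, and identify a word with its value on these permutations. We write $\E_\Gamma$ and $\P_\Gamma$ for the uniform measure on $\Hom(\Gamma,S_N)$. With $\Delta=\prod_jN!\,1_{\{R_j=1\}}$,
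\begin{equation}\label{eq:Delta}
\E[\Delta]=\frac{|\Hom(\Gamma,S_N)|}{(N!)^{|\cS|-m}},\qquad \E_\Gamma[F]=\frac{\E[F\Delta]}{\E[\Delta]}.
\end{equation}
Finally, let $\beta=\dim H_2(X;\mathbb F_2)$. Thus $2^\beta$ is the number of sets of relators in which every generator occurs an even number of times in total.

\subsection{Technical preliminary results}

Let $v_1,\dots,v_r$ be nonempty words of total length at most $N$. Sorting trajectories by their coincidences gives the standard formula \cite{Nic94,LP10}
\begin{equation}\label{eq:quotients}
\E\Big[\prod_i\fix v_i\Big]=\sum_Y\frac{(N)_{v(Y)}}{\prod_{s\in\cS}(N)_{e_s(Y)}}.
\end{equation}
Here $Y$ runs over the folded quotients of the disjoint union of cycles reading the $v_i$. The graph $Y$ has $v(Y)$ vertices and $e_s(Y)$ edges labelled $s$.

\begin{lemma}[Interpolation, cf.\ \cite{CGTV26}]\label{lem:markov}
Let $\Phi$ be a polynomial of degree at most $n$, and let $N_0\ge2n^2$ be a positive integer. If $|\Phi(1/N)|\le M$ for all integers $N\ge N_0$, then $\sup_{[0,1/N_0]}|\Phi^{(t)}|\le2M(2n^2N_0)^t$ for all $t\ge0$.
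\end{lemma}

\begin{proof}
On this interval Markov's inequality reads $\|\Phi'\|\le2n^2N_0\|\Phi\|$. Every point is within $1/(2N_0^2)$ of a sample point, so $\|\Phi\|\le M+\|\Phi\|/2$. Now iterate Markov's inequality.
\end{proof}

\begin{lemma}[Character estimates]\label{lem:characters}
The following hold for all sufficiently large $N$ and all $\lambda\vdash N$, with an absolute constant $c>0$.
\begin{enumerate}
\item If $\fix\sigma\le\sqrt N$, then $|\chi_\lambda(\sigma)|\le d_\lambda^{4/5}$.
\item If $\fix\sigma\le N/2$, then $|\chi_\lambda(\sigma)|\le e^{-c\dep\lambda}d_\lambda$.
\item For $0\le k\le N^{1/3}$, we have $\sum_{\dep\lambda>k}d_\lambda^{-1/20}\le N^{-k/100}$. In particular $\sum_\lambda d_\lambda^{-1}\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Larsen and Shalev \cite[Theorem 1.3]{LS08} prove that $|\chi_\lambda(\sigma)|\le d_\lambda^{\,1-\frac{\log(N/f)}{2\log N}+o(1)}$ uniformly, where $f=\max(\fix\sigma,1)$. This gives (1). Roichman \cite[Theorem 1]{Roi96} proves that $|\chi_\lambda(\sigma)|/d_\lambda\le\max(\lambda_1/N,\lambda_1'/N,\theta)^{c(N-\fix\sigma)}$ for an absolute $\theta<1$. This gives (2).

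For (3), put $l=\dep\lambda$. By \cite[Section 2]{LiS04}, we have $d_\lambda\ge\binom{N-l}{l}$ if $l\le N/4$, and $d_\lambda\ge e^{cN}$ otherwise. Thus $d_\lambda\ge N^{l/3}$ for $l\le\sqrt N$, and $d_\lambda\ge e^{cl}$ for all $l$. There are at most $2e^{3\sqrt l}$ partitions of depth $l$, and summing over $l>k$ gives the claim.
\end{proof}

Let $u=aba^{\pm1}b^{-1}$, with $a,b$ independent and uniform. As the characters of $S_N$ are real, Schur's lemma gives $\E\rho_\lambda(u)=d_\lambda^{-2}I$ for either sign. Hence
\begin{equation}\label{eq:zeta}
\zeta(\sigma):=N!\,\P[u\sigma=1]=\sum_\lambda\frac{\chi_\lambda(\sigma)}{d_\lambda}\le
\begin{cases}e^{3\sqrt N}&\text{for all }\sigma,\\ C&\text{if }\fix\sigma\le N/2.\end{cases}
\end{equation}

The last tool is due to Magee, Puder and van Handel for surface groups. Its extension to hyperbolic groups is attributed to de la Salle in \cite[Section 1.3]{MPvH25}, and the reduction to positive coefficients comes from \cite{MdlS24}. We include the argument for the form that we need.

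\begin{lemma}[Proper powers]\label{lem:powers}
Let $\Gamma$ be torsion-free and hyperbolic. If $\gamma\ne1$ is an $s$-th power, then $s\le C|\gamma|$. If $\mathcal P$ is the set of nontrivial proper powers, then every $x\in\C[\Gamma]$ satisfies
\[
\limsup_{p\to\infty}\Big(\sum_{\gamma\in\mathcal P}|x^p(\gamma)|\Big)^{1/p}\le\|\reg x\|.
\]
\end{lemma}

\begin{proof}
We use standard facts on hyperbolic spaces from \cite[Chapters III.H and III.$\Gamma$]{BH99}. Write $\gamma=gh^sg^{-1}$, where $h$ is shortest in its conjugacy class. The line $\ell$ through $g$ reading $\cdots hhh\cdots$ is an $|h|$-local geodesic. It is therefore a quasigeodesic with uniform constants, the finitely many short $h$ being treated separately. After cyclically permuting $h$, we may assume that $g$ is a vertex of $\ell$ nearest to $1$. Then $gh^s$ is nearest to $\gamma$. We claim that
\begin{equation}\label{eq:axis}
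|\gamma|\ge2|g|+|h^s|-C.
\end{equation}
If $|h^s|$ exceeds a constant $C_0$, this is the usual property of nearest point projections to a quasigeodesic. Otherwise apply that case to $\gamma^{s_0}$, for a suitable constant $s_0$. A geodesic $[1,\gamma^{s_0}]$ then passes within bounded distance of $\ell$, and it stays within bounded distance of $\bigcup_{0\le i<s_0}\gamma^i[1,\gamma]$. As $\ell$ is $\gamma$-invariant, $[1,\gamma]$ passes within bounded distance of $\ell$. This proves \eqref{eq:axis}, and $s\le C|\gamma|$ follows.

Let $s\ge2$. By \eqref{eq:axis} and the Morse lemma, the points $g$, $gh^s$, $gh$, $gh^2$ lie within bounded distance of $[1,\gamma]$, $[g,\gamma]$, $[g,gh^s]$, $[gh,gh^s]$, respectively. A path of length $L\ge1$ passes within $C\log(2L)$ of every point of a geodesic with the same endpoints. Apply this four times, to nested subpaths of a walk from $1$ to $\gamma$ with at most $p$ steps of bounded length. The walk must visit points
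\[
ge_1,\quad ghe_2,\quad gh^2e_3,\quad gh^se_4,\qquad |e_i|\le C\log(2p),
\]
in this order, where $C$ now also depends on the bound for the steps.

Fix $t$. Write $x^p$ as a product of factors $x^t$ and at most one lower power. Let $y_1,\dots,y_l$ be these factors with all coefficients replaced by their absolute values. There are at most $(Cp)^C$ choices of $s$, of the four times of visit, and of the $e_i$. For each choice, let $Y_0,\dots,Y_4$ be the products of the $y_i$ over the five time intervals. By the Cauchy--Schwarz inequality in $g$ and in $h$, the corresponding walks have total weight at most
\[
\sum_{g,h}Y_0(ge_1)Y_1(e_1^{-1}he_2)Y_2(e_2^{-1}he_3)Y_3(e_3^{-1}h^{s-2}e_4)Y_4(e_4^{-1}g^{-1})
\le\prod_{i=0}^4\|Y_i\|_2\le\prod_{i=1}^l\|\reg y_i\|.
\]
The rapid decay property of hyperbolic groups \cite{dlH88} gives $\|\reg y_1\|\le C't^{C'}\|x^t\|_2\le C't^{C'}\|\reg x\|^t$, with $C'$ independent of $t$. Let $p\to\infty$ and then $t\to\infty$.
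\end{proof}

\section{Asymptotics for stable characters of the relators}\label{sec:diagrams}

In this section we fix a tower $\Gamma$, words $v_1,\dots,v_r$ that are nontrivial in $\Gamma$ (possibly $r=0$), and $\bm k\in\Z_{\ge0}^m$. We estimate
\[
T_{\bm k}=\E\Big[\prod_{j=1}^m\Theta_{k_j}(R_j)\prod_{i=1}^r\fix v_i\Big]\qquad\text{as }N\to\infty .
\]
Only the order in $N$ matters here. Uniformity in the other parameters will come from Lemma \ref{lem:markov}.

\subsection{Reduction to diagrams}

\begin{definition}
A \emph{diagram} is a finite $2$-complex $Z$ without isolated vertices, whose edges are oriented and labelled by $\cS$. Each face is attached along a closed path reading a positive power of some $R_j$, and there are $r$ \emph{marked} closed paths reading $v_1,\dots,v_r$. Levels, sides and types are defined as for covers. We require that
\begin{itemize}
\item[(D1)] the sides lying on any one edge have distinct types;
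\item[(D2)] every edge that is not on a marked path carries at least two sides.
\end{itemize}
A diagram need not be connected or folded.
\end{definition}

For $I,J\in[N]_k$, let $\kappa_{I,J}$ be the partial injection of $[k]$ that sends $s$ to $s'$ when $I_s=J_{s'}$. It decomposes into paths and cycles. Put $\delta(I,J)=k-\cyc\kappa_{I,J}$.

\begin{lemma}[Kernel estimate]\label{lem:kernel}
Let $P$ be the orthogonal projection onto the part of $\cV_k$ with $\lambda_1=N-k$. There is an operator $Q=PQP$, commuting with $S_N$, such that $\Theta_k(\sigma)=\Tr_{\cV_k}(Q\sigma)$ and, uniformly in $I,J$,
\[
P(I,J)=O(N^{-\delta(I,J)}),\qquad Q(I,J)=O(N^{k-\delta(I,J)}).
\]
If the two kernels are extended by zero to $[N]^k\times[N]^k$, their sums over any single coordinate vanish.
\end{lemma}

\begin{proof}
Let $L=N^{-1}\sum_t(1-t)$, the sum being over the transpositions of $S_N$. By the content formula, $L$ acts on $V_\lambda$ by the scalar $l+O(1/N)$ when $\lambda_1=N-l$ and $l\le k$. So $P=\frac1{2\pi i}\oint_{|z-k|=1/2}(z-L)^{-1}dz$. The minimal polynomial of $L$ has bounded degree and coefficients, and it is bounded away from zero on the contour. Hence $P$ is a polynomial in $L$ with bounded degree and coefficients.

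The bound $M(I,J)=O(N^{-\delta(I,J)})$ holds for the identity matrix, and we check that it passes from $M$ to $LM$. At most $kN$ transpositions move $I$. Boundedly many of them are supported on the entries of $I$ and $J$, and these change $\delta(I,J)$ by at most one. Each of the others replaces an entry of $I$ by a point outside $J$, which cannot decrease $\delta(I,J)$. This proves the estimate for $P$.

Writing $c(\square)$ for the content of a box, the hook length formula gives
\[
\frac{d_{\mu[N]}}{d_\mu}=\binom Nk\prod_{\square\in\mu}\frac{N-k-c(\square)}{N-k+1-c(\square)}.
\]
We may therefore take $Q=\Omega P$, where $\Omega=\binom Nk\prod_{i=1}^k\big(1-(N-k+1-\xi_i)^{-1}\big)$ and the $\xi_i$ are the Jucys--Murphy elements of $\C[S_k]$. Each $\xi_i$ is a sum of transpositions. Expanding in geometric series, we find that the coefficient of $\pi$ in $\Omega$ is $O(N^{k-|\pi|})$. Permuting the coordinates of $I$ by $\pi$ changes $\delta(I,J)$ by at most $|\pi|$, so the estimate for $Q$ follows.

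Finally, the functions that do not depend on a given coordinate form a copy of $\cV_{k-1}$, which is orthogonal to the range of $P$.
\end{proof}

The next proof follows the scheme of \cite{Cas26}. The estimate for $Q$ ensures that a face reading a high power of $R_j$ is counted only once.

\begin{proposition}[Diagram bound]\label{prop:diagram}
Suppose that $\eu(Z)\le e$ for every diagram $Z$. Then $T_{\bm k}=O(N^e)$. If $\bm k\ne0$, it suffices to assume the inequality for diagrams with at least one face.
\end{proposition}

\begin{proof}
Write $\Theta_{k_j}(R_j)$ as a trace on $\cV_{k_j}$, with $Q$ before the first letter and $P$ between consecutive letters. Write $\fix v_i$ as a trace on $\C^N$, with the identity matrix between cyclically consecutive letters. Expand in coordinates. Each letter of $R_j$ gives $k_j$ \emph{strands}, and each letter of $v_i$ gives one. A strand with label $s^{\pm1}$ has a tail index $y$ and a head index $z$, and contributes the factor $1_{\{ys=z\}}$.

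All partitions of strands below have blocks with a single label $s$. By M\"obius inversion, the expectation of the product of the strand factors is
\[
\sum_\theta\frac1{\prod_s(N)_{\#\theta_s}}\sum_{\alpha,\alpha'\ge\theta}\mathrm{M\ddot ob}(\theta,\alpha)\,\mathrm{M\ddot ob}(\theta,\alpha')\,1_\alpha(\text{tails})\,1_{\alpha'}(\text{heads}).
\]
Here $\#\theta_s$ is the number of blocks with label $s$, and $1_\alpha$ requires the indices to be constant on the blocks of $\alpha$. Fix $\theta,\alpha,\alpha'$ and sum over the indices. By Lemma \ref{lem:kernel}, the sum vanishes if a relator strand is a singleton of $\alpha$. It also vanishes if two strands of the same letter of a relator lie in one block of $\alpha$, since the kernels are supported on injective tuples. We assume that neither happens, and take absolute values.

Bound each $|P(I,J)|$ by a constant times $\sum_\kappa N^{\cyc\kappa-k}\prod_{s\in\operatorname{dom}\kappa}1_{\{I_s=J_{\kappa(s)}\}}$, where $\kappa$ runs over the partial injections. Bound $|Q(I,J)|$ by $N^k$ times the same expression. Once a $\kappa$ is chosen at each corner, the sum over the indices equals $N^v$, where $v$ is the number of classes of indices forced to be equal.

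If some $\kappa$ has $b$ paths, close each of them into a cycle. This raises $\cyc\kappa$ by $b$ and lowers $v$ by at most $b$. So for an upper bound we may assume that every $\kappa$ is a permutation. Call these permutations $\pi_{j,p}$, where $p$ runs over the corners of $R_j$. The exponent of $N$ is now
\[
v(\alpha,\alpha')-\#\theta+\sum_j\Big(k_j-\sum_p|\pi_{j,p}|\Big).
\]
The permutations join the strands of $R_j$ into $\cyc(\prod_p\pi_{j,p})\ge k_j-\sum_p|\pi_{j,p}|$ closed curves, each reading a power of $R_j$. Moreover
\[
v(\alpha,\alpha')\le v(\alpha,\theta)\le v(\alpha,\alpha)+\#\theta-\#\alpha .
\]
Form $Z$ with the $v(\alpha,\alpha)$ classes as vertices, the blocks of $\alpha$ as edges, and a face along each of these closed curves. Our two assumptions on $\alpha$ give (D1) and (D2), and the exponent is at most $\eu(Z)$. If $\bm k\ne0$, then $Z$ has a face.
\end{proof}

\subsection{The Euler characteristic of a diagram}

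By (D1), an edge of level $j$ carries at most two sides of faces of level $j$. Join two such faces when they share an edge of level $j$, and call the resulting classes of faces \emph{pieces}. A piece of level $j$ is \emph{closed} if each of its edges of level $j$ carries two of its sides. The following is a negative curvature property in the spirit of Wise \cite{Wis04}.

\begin{lemma}\label{lem:euler}
Let $Z$ be a connected component of a diagram. Then $\eu(Z)\le0$. If $\eu(Z)=0$, then $Z$ contains a marked path and $\pi_1Z\cong\Z$.
\end{lemma}

\begin{proof}
Let $n$ be the number of closed pieces, and remove one open face from each of them. We collapse the remaining faces, from level $m$ down to level $1$. In each piece, choose a spanning tree of the face adjacency graph. Root it at the removed face, or else at a face with an edge of the level of the piece that carries only one of its sides. Collapse the root through that edge in the second case, and then collapse the other faces through the edges of the tree. The result is a connected graph $Z^*$ with the same vertices as $Z$, and
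\[
\eu(Z)=1-b_1(Z^*)+n .
\]
Let $Z_{<j}$ and $Z^*_{<j}$ consist of all vertices and of the cells of level less than $j$. The collapses respect levels, so these two complexes have the same connected components on the vertex set.

Consider a closed piece of level $j$ whose faces read $k$ copies of $R_j$ in total. Take these faces as disjoint polygons, shrink each segment reading $w_j$ to a point, and glue the sides that lie on the same edge. By (D1), we obtain a closed surface $\Sigma$ that is a $k$-sheeted branched cover of the torus or Klein bottle made of one square. So $\Sigma$ has $2k$ edges, at most $k$ faces and at most $k$ vertices. At least $k+1$ of its edges survive in $Z^*$. Edge ends at the same vertex of $\Sigma$ are joined in $Z$ by segments reading $w_j^{\pm1}$. Therefore the surviving edges have their endpoints in at most $k$ components of $Z^*_{<j}$, and adding them raises $b_1$ by at least $2$.

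Suppose that $n\ge1$, and let $j$ be the lowest level of a closed piece. Then $Z_{<j}$ collapses to $Z^*_{<j}$. Going around a vertex of $\Sigma$ gives a closed path in $Z_{<j}$ that reads a nonzero power of $w_j$, and this power is nontrivial in $\Gamma$. Hence $b_1(Z^*_{<j})\ge1$. Altogether $b_1(Z^*)\ge2n+1$, so $\eu(Z)\le-n<0$.

Suppose that $n=0$. Then $Z$ is homotopy equivalent to the graph $Z^*$. It contains a marked path, since otherwise (D2) would make its pieces of highest level closed. That path is essential, so $b_1(Z^*)\ge1$, and both claims follow.
\end{proof}

To exclude the borderline case we choose the marked words with care. We use one-ended spanning forests of dual graphs, a device known from the study of treeability \cite{CGMT21}.

\begin{lemma}[Adapted words]\label{lem:adapted}
Every maximal cyclic subgroup of $\Gamma$ is conjugate to $\langle\omega\rangle$ for a cyclically reduced word $\omega$ with the following property. Let $X_\omega$ be the cover associated with $\langle\omega\rangle\backslash\Gamma$, and let $c_\omega$ be the closed path reading $\omega$ at its base point. For every finite nonempty set of faces of $X_\omega$, some edge outside $c_\omega$ carries exactly one side of these faces.
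\end{lemma}

\begin{proof}
Take the cover associated with the given subgroup. By Lemma \ref{lem:dual}, all components of its dual graphs are infinite, because a finite index subgroup of $F(a_j,b_j)$ is not cyclic.

In each $\cD_j$ choose a maximal family of disjoint rays, and orient them towards infinity. The remaining vertices form finite components, by K\"onig's lemma. Attach a spanning tree of each such component to a ray by one edge, and orient it towards that ray. Every face $f$ now has an outgoing edge $e(f)$ leading to its \emph{parent}, and there are no cycles. By local finiteness, every face has finitely many descendants.

A passage of a path through $e(f)$ can be replaced by the rest of the boundary of $f$. The only forest edges of level $j$ that this introduces are the $e(f')$ for children $f'$ of $f$, and no edge of higher level is introduced. Working from level $m$ downwards, we can thus homotope a generator of the fundamental group off all forest edges in finitely many steps. Reduce the resulting closed path cyclically, move the base point onto it, and let $\omega$ be its label.

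Given a finite nonempty set of faces, choose in it a face $f$ of the highest level whose parent is not in the set. Then $e(f)$ is the required edge.
\end{proof}

We fix one such word for each conjugacy class of maximal cyclic subgroups, and call these words \emph{adapted}.

\begin{proposition}[Order of the stable terms]\label{prop:order}
We always have $T_{\bm k}=O(1)$. If $\bm k\ne0$ and every $v_i$ is a positive power of an adapted word, in particular if $r=0$, then $T_{\bm k}=O(1/N)$.
\end{proposition}

\begin{proof}
The first claim follows from Proposition \ref{prop:diagram} and Lemma \ref{lem:euler}. For the second, it suffices to show that a component $Z$ with $\eu(Z)=0$ has no face.

Base $Z$ at the start of a marked path, which reads $\omega^s$, say. The image of $\pi_1Z$ in $\Gamma$ is cyclic and contains $\omega^s$, so it lies in $\langle\omega\rangle$. Hence $Z$ maps to $X_\omega$, preserving labels and types. If another marked path reads $\omega'^{\,s'}$ and starts above the coset $\langle\omega\rangle g$, then $g\omega'^{\,s'}g^{-1}\in\langle\omega\rangle$. This forces $\omega'=\omega$, and $g\in\langle\omega\rangle$ by malnormality. So all marked paths of $Z$ map into $c_\omega$.

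Suppose that $Z$ has faces, and apply Lemma \ref{lem:adapted} to their images. We obtain an edge $e$ outside $c_\omega$ with a single side on it. Take a side in $Z$ above this side. Its edge is not on a marked path, so by (D1) and (D2) it carries a second side, of a different type. The image of that side also lies on $e$, which is a contradiction.
\end{proof}

\section{Asymptotic expansion for uniformly random homomorphisms}\label{sec:expansion}

\subsection{An a priori bound}

The weight $\zeta$ in \eqref{eq:zeta} can be as large as $p(N)$. We therefore need a strong bound on the event that a nontrivial element has many fixed points. Call a sequence of subsets of $\Hom(\Gamma,S_N)$ \emph{negligible} if their sizes are at most $(N!)^{|\cS|-m-\eta}$ for some $\eta>0$ and all large $N$. The proof below is a coding argument, related to the bound of sofic dimension by cost \cite{DKP14}.

\begin{lemma}[A priori bound]\label{lem:apriori}
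For $\gamma\in\Gamma\setminus\{1\}$ and $\varepsilon>0$, the set of $\phi$ with $\fix\phi(\gamma)\ge\varepsilon N$ is negligible.
\end{lemma}

\begin{proof}
We use induction on $m$. Constants may depend on $\gamma$ and $\varepsilon$. Let $\cD=\bigsqcup_j\cD_j$ be the dual graph of the cover defined by $\phi$. For $m=0$ it is empty and Step 1 is not needed.

\medskip\noindent\textbf{Step 1.} We show that for every $\delta>0$, outside a negligible set, $\cD$ contains at most $\delta N$ disjoint cycles.

There are at most $mN/L$ disjoint cycles of length greater than $L$. By Lemma \ref{lem:dual}, the vertices on shorter cycles are fixed points of boundedly many nontrivial elements of the groups $F(a_j,b_j)$. So it suffices to prove the lemma for such elements.

By \eqref{eq:zeta}, a homomorphism of $\Gamma_{j-1}$ has at most $N!\,e^{3\sqrt N}$ extensions to $\Gamma_j$. Thus $|\Hom(\Gamma_j,S_N)|\le(N!)^{|\cS_j|-j+o(1)}$, and the preimage of a negligible set under restriction is negligible. With the induction hypothesis, this settles the case $j<m$.

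Let $\gamma'\in F(a_m,b_m)\setminus\{1\}$ and $\varepsilon'>0$. By the case of height $0$, at most $(N!)^{2-\eta}$ pairs $(a_m,b_m)$ have $\fix\gamma'\ge\varepsilon'N$. This set of pairs is invariant under conjugation, and the centralizer of $\sigma$ has order at most $N^{\cyc\sigma}$. So at most $(N!)^{1-\eta}N^{\cyc\sigma}$ of these pairs satisfy $u_m\sigma=1$. Now take $\sigma=\phi(w_m)$ and note that $\cyc\sigma\le N/L+\sum_{t\le L}\fix\sigma^t$ for every $L$. By induction, $\cyc\sigma\le\eta N/2$ outside a negligible set. This settles the case $j=m$.

\medskip\noindent\textbf{Step 2.} Let $Y$ be a subgraph of the cover, and let $\cD\setminus Y$ be $\cD$ with the edges of $Y$ deleted. Call a component of $\cD\setminus Y$ \emph{enclosed} if its vertices span no cycle in $\cD$. An enclosed component with $t$ vertices is a tree. Exactly $2t+2$ edges of $\cD$ leave it, and they all belong to $Y$.

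We claim that every fixed point $v$ of $\phi(\gamma)$ lies in a connected subgraph $Y_v$ that contains a cycle, has at most $B$ edges, and encloses no component. Here $B$ depends only on $\gamma$.

Start with the subgraph $Y$ traced by the closed path reading $\gamma$ at $v$. Suppose that it encloses a component of level $j$. Gluing the faces of this component along its tree edges gives a disc. The boundary of the disc traverses each of the $2t+2$ leaving edges exactly once, and otherwise uses edges of lower level. Add these lower edges to $Y$, and delete one of the leaving edges. The new graph is connected and still contains an essential closed path, since the deleted edge can be bypassed around the disc. It has fewer edges of level $j$ and the same edges of higher level, and its size has grown by at most a constant factor. Treating the levels in decreasing order proves the claim.

\medskip\noindent\textbf{Step 3.} Suppose that $\fix\phi(\gamma)\ge\varepsilon N$. Choose greedily $n\ge\delta_0N$ fixed points whose pairwise distances exceed a large constant, where $\delta_0>0$ is independent of $N$. The constant is chosen so that the graphs $Y_v$ are disjoint, and so that no connected set of at most $4B$ faces touches two of them. Put $Y=\bigcup_vY_v$.

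An enclosed component of $\cD\setminus Y$ has more than $4B$ vertices, since otherwise a single $Y_v$ would enclose it. Hence more than $8B$ edges leave it, and there are at most $2Bn/(8B)=n/4$ enclosed components. By Step 1, outside a negligible set there are at most $n/4$ other components. So $\cD\setminus Y$ has a spanning forest with at least $mN-n/2$ edges. Root each of its trees, and choose in each $Y_v$ one \emph{special} edge that lies on a cycle.

Order the edges of the cover as follows. First come those that are neither special nor in the forest, and then the special edges. The forest edges come last, by increasing level and from the leaves towards the roots. The endpoints of a special edge are joined by the rest of its cycle. The endpoints of a forest edge are joined by the rest of the boundary of its child face. In both cases the joining path has bounded length and consists of earlier edges.

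Encode $\phi$ by recording, for each $(v,s)\in[N]\times\cS$, the label of this path if the edge is special or in the forest, and the point $v\phi(s)$ otherwise. The code determines $\phi$, by induction along the order. At least $mN+n/2$ of its entries are words of bounded length. Hence there are at most $C^NN^{(|\cS|-m-\delta_0/2)N}$ codes, which proves the lemma.
\end{proof}

\subsection{Multi-trace statistics}

A \emph{monomial of degree at most $q$} is a product of at most $q$ entries of the permutation matrices of the generators. A \emph{signed monomial} is a monomial multiplied by the signs of some of the generators. A \emph{trace polynomial of length at most $q$} is a linear combination $F$ of products $\prod_i\fix v_i$, where the words $v_i$ are nontrivial in $\Gamma$ and have total length at most $q$. The empty product is allowed. The coefficients do not depend on $N$, and $\|F\|_1$ is the sum of their absolute values.

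\begin{proposition}[Truncation]\label{prop:truncation}
For every $q\ge1$ there are $k_1,\dots,k_m\le Cq$ such that, for all $N\ge(Cq)^C$ and all signed monomials $f$ of degree at most $q$,
\[
\Big|\E[f\Delta]-\E\Big[f\prod_{j=1}^m(1+\sgn R_j)W_{k_j}(R_j)\Big]\Big|\le N^{-q}.
\]
\end{proposition}

\begin{theorem}[Multi-trace expansion]\label{thm:multi}
Let $\Gamma$ be a tower and let $F$ be a trace polynomial of length at most $q$.
\begin{enumerate}
\item The ratio $|\Hom(\Gamma,S_N)|/(N!)^{|\cS|-m}$ has an asymptotic expansion to all orders in nonnegative powers of $1/N$, with constant term $2^\beta$.
\item The expectation $\E_\Gamma[F]$ has such an expansion as well. We denote its constant term by $\nu(F)$. If all words in $F$ are positive powers of adapted words, then $\nu(F)=\lim_N\E[F]$.
\item Let $1\le r\le q$ be an integer. Suppose that $\|F\|_1\le2^qM$, and that $|F|\le MN^r$ on $\Hom(\Gamma,S_N)$ for all $N\ge2q$. Then
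\[
|\nu(F)|+N\,\big|\E_\Gamma[F]-\nu(F)\big|\le(Cq)^{Cr}M\qquad\text{for all }N\ge(Cq)^C .
\]
\end{enumerate}
\end{theorem}

We prove the two statements together, by induction on the height. The proposition is trivial for $m=0$.

\begin{proof}[Proof of Theorem \ref{thm:multi}, given Proposition \ref{prop:truncation} for the same tower]
The function $F$ is a combination of monomials of degree at most $q$, whose coefficients have absolute sum at most $\|F\|_1N^q$. Apply the proposition with a parameter $q'\ge q$, and expand $\prod_j(1+\sgn R_j)$. Exactly $2^\beta$ of the terms are identically $1$. Each of the others is a nonempty product of signs of generators, and it is orthogonal to all monomials of degree at most $N-2$. Therefore, for $N\ge(Cq')^C$,
\begin{equation}\label{eq:approx}
\big|2^{-\beta}\E[F\Delta]-\Psi(\tfrac1N)\big|\le\|F\|_1N^{q-q'},\qquad\text{where }\Psi(\tfrac1N)=\E\Big[F\prod_jW_{k_j}(R_j)\Big].
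\end{equation}

Express the stable characters through numbers of fixed points and apply \eqref{eq:quotients}. The words that occur have total length at most $L\le Cq'$, and the dimensions $d_{\mu[N]}$ are polynomials in $N$. So $\Psi$ is a rational function. With $g(z)=\prod_{t<L}(1-tz)^{|\cS|}$, the product $g\Psi$ is a Laurent polynomial with exponents at most $Cq'$. By Proposition \ref{prop:order}, $\Psi(1/N)$ stays bounded as $N\to\infty$. Hence $g\Psi$ is a polynomial.

Since $q'$ is arbitrary, $\E[F\Delta]$ has an expansion to all orders. For powers of adapted words, Proposition \ref{prop:order} gives $\Psi(1/N)=\E[F]+O(1/N)$. The case $F=1$ proves (1), and then \eqref{eq:Delta} proves (2).

For (3), take $q'=3q$. The error in \eqref{eq:approx} is then at most $M/N$, and $\nu(F)=\Psi(0)$. By (1) and the bound on $F$, the polynomial $\Phi(z)=z^rg(z)\Psi(z)$ satisfies $|\Phi(1/N)|\le CM$ for all $N\ge(Cq)^C$. Its degree is at most $Cq$. By Lemma \ref{lem:markov}, its derivatives of orders $r$ and $r+1$ are at most $(Cq)^{Cr}M$ on $[0,(Cq)^{-C}]$. As $\Phi$ vanishes to order $r$ at $0$, Taylor's theorem gives
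\[
|\Psi(0)|+N\,\big|(g\Psi)(\tfrac1N)-\Psi(0)\big|\le(Cq)^{Cr}M .
\]
It remains to use $g(1/N)\ge1-Cq^2/N$, $|2^{-\beta}\E[\Delta]-1|\le C/N$ and \eqref{eq:approx}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:truncation}, given both statements in height $m-1$]
Write $\Gamma'=\Gamma_{m-1}$ and $\Delta'=\prod_{j<m}N!\,1_{\{R_j=1\}}$, and drop the index $m$ from $a_m,b_m,u_m,w_m,R_m$. Put $k=300q$ and $\mathcal T=\sum_{\dep\lambda>k}d_\lambda\chi_\lambda$. We assume throughout that $N\ge(Cq)^C$. Our main task is to prove
\begin{equation}\label{eq:tail}
\big|\E[f\Delta'\,\mathcal T(R)]\big|\le\tfrac12N^{-q}.
\end{equation}
The left side is $\E[\Delta']\le C$ times $|\E_{\Gamma'}\E_{a,b}[f\,\mathcal T(u\sigma)]|$, where $\sigma=\phi(w)$ and $\phi$ is uniform in $\Hom(\Gamma',S_N)$. We split this expectation according to the event $\mathcal G=\{\fix\sigma\le\sqrt N\}$.

\medskip\noindent\textbf{Step 1: the complement of $\mathcal G$.}
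Theorem \ref{thm:multi}(3) for $\Gamma'$ gives $\E_{\Gamma'}[(\fix\sigma)^r]\le(Cr)^{Cr}$ with $r=2500q$. Therefore
\[
\P_{\Gamma'}[\mathcal G^c]\le(Cr)^{Cr}N^{-r/2}\le N^{-625q}.
\]
Lemma \ref{lem:apriori} and Theorem \ref{thm:multi}(1) give $\P_{\Gamma'}[\fix\sigma>N/2]\le e^{-N}$. By \eqref{eq:delta}, we have $\E_{a,b}|\mathcal T(u\sigma)|\le\zeta(\sigma)+2N^{2k}$. Using \eqref{eq:zeta}, we see that $\mathcal G^c$ contributes at most
\[
(C+2N^{600q})N^{-625q}+e^{3\sqrt N-N}\le N^{-2q}.
\]

\medskip\noindent\textbf{Step 2: the event $\mathcal G$.}
Factor $f=f_0(\phi)f_1(a)f_2(b)$, where the factors take values in $\{0,\pm1\}$. Unless it vanishes identically, $f_2$ is supported on a coset of the pointwise stabilizer of at most $q$ points. Let $H$ be the group of even permutations in this stabilizer. Its index in $S_N$ is $n\le2N^q$, and $f_2$ is a signed sum of the indicators of two cosets $b_0H$.

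Fix one such coset and a partition $\lambda$, and write $\rho=\rho_\lambda$ and $d=d_\lambda$. Their contribution is at most $d\,|\Tr(AB)|$ in absolute value, where
\[
A=\E_a\E_{h\in H}\big[f_1(a)\,\rho(ab_0ha^{\epsilon}h^{-1}b_0^{-1})\big],\qquad B=\E_{\Gamma'}\big[f_01_{\mathcal G}\,\rho(\sigma)\big].
\]
Averaging over conjugation by $H$ is the orthogonal projection onto the commutant of $\rho(H)$. Let $(e_i)$ be an orthonormal basis of this commutant for the Hilbert--Schmidt norm $\|\cdot\|_2$. It has $\E_{h\in H}[\chi_\lambda(h)^2]\le n$ elements. By Frobenius reciprocity, every irreducible constituent of $\rho|_H$ has dimension at least $d/n$. Each singular value of $e_i$ has at least this multiplicity, so $\|e_i\|\le\sqrt{n/d}$. Schur orthogonality gives $\E_a|\Tr(\rho(a)M)|^2=\|M\|_2^2/d$ for every matrix $M$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:AB}
|\Tr(AB)|\le\sum_i\E_a\big|\Tr(e_i^*\rho(a^\epsilon))\,\Tr(\rho(ab_0)e_i\rho(b_0^{-1})B)\big|\le(n/d)^{3/2}\|B\|_2 .
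\end{equation}

To bound $B$, decompose $\chi_\lambda^2=\sum_\kappa g_\kappa\chi_\kappa$. Then $\sum_\kappa g_\kappa d_\kappa=d^2$. Also $g_\kappa\le d_\kappa$, because $g_\kappa$ is the multiplicity of $V_\lambda$ in $V_\lambda\otimes V_\kappa$. Let $(\sigma',\mathcal G')$ be an independent copy of $(\sigma,\mathcal G)$. The law of $\sigma'$ is invariant under conjugation, so Lemma \ref{lem:characters}(1) gives
\[
\|B\|_2^4\le\E_{\Gamma'}\big[1_{\mathcal G}1_{\mathcal G'}\chi_\lambda(\sigma^{-1}\sigma')^2\big]
=\sum_\kappa\frac{g_\kappa}{d_\kappa}\,\E_{\Gamma'}[1_{\mathcal G}\chi_\kappa(\sigma)]^2\le\sum_\kappa g_\kappa d_\kappa^{3/5}.
\]
The terms with $d_\kappa\ge\sqrt d$ add up to at most $d^{9/5}$. The others add up to at most $d^{13/10}\sum_\kappa d_\kappa^{-1}\le3d^{13/10}$. Hence $\|B\|_2\le2d^{9/20}$. By \eqref{eq:AB} and Lemma \ref{lem:characters}(3), the event $\mathcal G$ contributes at most
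\[
CN^{3q/2}\sum_{\dep\lambda>k}d_\lambda^{-1/20}\le CN^{-3q/2}.
\]
Together with Step 1, this proves \eqref{eq:tail}.

\medskip\noindent\textbf{Step 3: the remaining relators.}
We can write $W_k(\sigma)=\Tr_{\cV_k}(Q'\sigma)$, where $Q'$ is scalar on each isotypic component and $\|Q'\|\le N^k$. Expanding in coordinates shows that $f\,(1+\sgn R)W_k(R)$ is a combination of signed monomials of degree at most $q+k|R|$. The absolute sum of its coefficients is at most $2N^{(3+|R|)k}$. Apply the induction hypothesis to the tower $\Gamma'*F(a,b)$, which has height $m-1$, with parameter $2q+(3+|R|)k$. This replaces $\Delta'$ by its truncation, with an error at most $2N^{-2q}$. Combining this with \eqref{eq:delta} and \eqref{eq:tail} completes the induction.
\end{proof}

\subsection{Smooth test functions}\label{sec:smooth}

Fix a partition $\mu\vdash k$ with $k\ge1$, and put $\varrho_N=\rho_{\mu[N]}\circ\phi_N$. For $\gamma\ne1$, the function $\Tr\varrho_N(\gamma)$ is a trace polynomial, because $\Gamma$ is torsion-free. So the limit
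\[
\upsilon(\gamma)=\lim_{N\to\infty}\E_\Gamma[\Tr\varrho_N(\gamma)]
\]
exists. Put $\upsilon(1)=0$ and extend $\upsilon$ linearly to $\C[\Gamma]$. Fix also a nonzero self-adjoint $x\in\C[\Gamma]$, and let $K$ be the absolute sum of its coefficients. From now on, constants may depend on $\mu$ and $x$.

\begin{theorem}[Expansion for smooth test functions]\label{thm:smooth}
There is a distribution $\nu_x$ supported in $[-K,K]$ such that $\nu_x(h)=\upsilon(h(x))$ for polynomials $h$, and such that every $h\in C^\infty(\R)$ satisfies
\[
\E_\Gamma\big[\Tr h(\varrho_N(x))\big]=d_{\mu[N]}\,\tau(h(\reg x))+\nu_x(h)+O(1/N).
\]
\end{theorem}

\begin{proof}
Let $h$ be a polynomial of degree at most $n$, where $n\ge1$, and let $\|h\|$ be its supremum on $[-K,K]$. The element $h(x)=\sum_\gamma c_\gamma\gamma$ is supported on at most $C^n$ elements, of length at most $Cn$, and $|c_\gamma|\le\|h\|$. The trace polynomial
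\[
F=\sum_{\gamma\ne1}c_\gamma\Tr\varrho_N(\gamma)=\Tr h(\varrho_N(x))-d_{\mu[N]}\,\tau(h(\reg x))
\]
satisfies $|F|\le2\|h\|N^k$. Apply Theorem \ref{thm:multi}(3) with $M=2\|h\|$, $r=k$ and $q=Cn$. For $N\ge Cn^C$ we obtain
\begin{equation}\label{eq:master}
|\upsilon(h(x))|+N\,\big|\E_\Gamma[F]-\upsilon(h(x))\big|\le Cn^C\|h\| .
\end{equation}
After enlarging $C$, the bound on $|F|$ extends \eqref{eq:master} to all $N\ge2k$.

Now expand a smooth $h$ in Chebyshev polynomials on $[-K,K]$. Integration by parts bounds the $n$-th coefficient by $C_L(1+n)^{-L}\|h\|_{C^L[-K,K]}$ for every $L$. For a sufficiently large fixed $L$ we can thus sum \eqref{eq:master} over the expansion. This defines $\nu_x$ as a distribution and proves the estimate.
\end{proof}

\section{Applications of the asymptotic expansions}\label{sec:applications}

\subsection{Poisson limit theorem}

\begin{theorem}[Poisson statistics]\label{thm:poisson}
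Let $\Gamma$ be a tower, and let $\gamma_1,\dots,\gamma_l$ generate pairwise nonconjugate maximal cyclic subgroups. Let $\sigma_1,\dots,\sigma_l$ be independent uniform permutations. Every mixed moment of the variables $\fix\phi_N(\gamma_i^s)$, $s\ge1$, differs by $O(1/N)$ from the corresponding moment of the variables $\fix\sigma_i^s$.

In particular, the numbers of $t$-cycles of $\phi_N(\gamma_i)$ converge jointly to independent Poisson variables of mean $1/t$, and $\E_\Gamma[\fix\phi_N(\gamma_1^s)]$ converges to the number of divisors of $s$.
\end{theorem}

\begin{proof}
Conjugation and inversion preserve cycle types, so we may assume that the $\gamma_i$ are adapted words $\omega_i$. By Theorem \ref{thm:multi}(2), we may then replace $\E_\Gamma$ by $\E$. In the free group on $\cS$, the words $\omega_i$ are cyclically reduced, are not proper powers, and generate pairwise nonconjugate subgroups.

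Every graph $Y$ in \eqref{eq:quotients} therefore has minimum degree at least $2$. It contributes $1+O(1/N)$ if it is a disjoint union of cycles, and $O(1/N)$ otherwise. In the first case each cycle reads a power of a unique $\omega_i$, in a unique direction, and the starting points on it differ by multiples of $|\omega_i|$. So the number of these quotients is the same as when the $\omega_i$ are distinct letters. The last assertions follow by the method of moments from the classical results for a uniform permutation.
\end{proof}

\subsection{Strong convergence}

\begin{theorem}[Strong convergence]\label{thm:strong}
Let $\Gamma$ be a tower, let $\mu$ be a nonempty partition, and let $\phi_N$ be uniform in $\Hom(\Gamma,S_N)$. For every $x\in\C[\Gamma]$,
\[
\big\|\rho_{\mu[N]}(\phi_N(x))\big\|\longrightarrow\|\reg x\|\qquad\text{in probability.}
\]
For each $\varepsilon>0$, the left side exceeds $\|\reg x\|+\varepsilon$ with probability $O(1/N)$.
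\end{theorem}

\begin{proof}
Passing to $x^*x$, we may assume that $x$ is self-adjoint and nonzero. We use the notation of Section \ref{sec:smooth}. Write $\gamma\ne1$ as $\gamma_0^s$, where $\langle\gamma_0\rangle$ is maximal cyclic and $s\ge1$. By Theorem \ref{thm:poisson},
\[
\upsilon(\gamma)=\lim_N\E[\chi_{\mu[N]}(\sigma^s)],
\]
where $\sigma$ is uniform. This vanishes for $s=1$. In general $|\upsilon(\gamma)|\le Cs^{2k}$, since $\fix\sigma^n$ is at most $n$ times the number of cycles of length at most $n$, and the cycle counts have Poisson limits of mean at most $1$. Lemma \ref{lem:powers} now gives
\[
\limsup_{p\to\infty}|\nu_x(t^p)|^{1/p}=\limsup_{p\to\infty}|\upsilon(x^p)|^{1/p}\le\|\reg x\| .
\]
A compactly supported distribution whose moments have exponential growth rate at most $\theta$ is supported in $[-\theta,\theta]$, see \cite[Section 4]{CGTV26}. So $\nu_x$ is supported in $I=[-\|\reg x\|,\|\reg x\|]$.

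Choose a smooth $h\ge0$ that vanishes near $I$ and equals $1$ at distance at least $\varepsilon$ from $I$. Both main terms in Theorem \ref{thm:smooth} vanish, so
\[
\P_\Gamma\big[\|\varrho_N(x)\|\ge\|\reg x\|+\varepsilon\big]\le\E_\Gamma\big[\Tr h(\varrho_N(x))\big]=O(1/N).
\]

For the lower bound, Theorem \ref{thm:multi}(2) gives $\E_\Gamma|\Tr\varrho_N(\gamma)|^2=O(1)$ for $\gamma\ne1$. Hence the normalized trace of $\varrho_N(x)^{2p}$ converges in probability to $\tau(x^{2p})$, for every $p$. Since $\tau(x^{2p})^{1/(2p)}\to\|\reg x\|$, the proof is complete.
\end{proof}

\begin{theorem}[Spectral gap and subgroup growth]
Let $\Gamma$ be a noncyclic tower and fix $k\ge1$. With probability $1-O(1/N)$, the action $\phi_N$ is $k$-transitive. The largest modulus of a nontrivial eigenvalue of its Schreier graph on $[N]_k$ converges in probability to the spectral radius of the Cayley graph of $(\Gamma,\cS)$. The number of subgroups of index $N$ in $\Gamma$ is
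\[
\big(2^\beta+O(1/N)\big)\,N\,(N!)^{|\cS|-m-1}.
\]
\end{theorem}

\begin{proof}
The orthogonal complement of the constants in $\cV_k$ is a sum of representations $V_{\mu[N]}$ with $1\le|\mu|\le k$. Apply Theorem \ref{thm:strong} to $x=\sum_{s\in\cS}(s+s^{-1})$. The group $\Gamma$ contains a nonabelian free group, so $\|\reg x\|<2|\cS|$ by Kesten's theorem. Thus the Schreier graph is connected with probability $1-O(1/N)$. The number of subgroups of index $N$ is the number of transitive homomorphisms divided by $(N-1)!$, so the last claim follows from Theorem \ref{thm:multi}(1).
\end{proof}

\subsection{Failure in genus zero}

Let $w=[x,y]$, and glue the four boundary circles of a four-holed sphere to a wedge of two circles, along $w,w^{-1},w,w^{-1}$. The fundamental group is
\[
\Lambda=\big\langle x,y,t_1,t_2,t_3\ \big|\ w\cdot t_1w^{-1}t_1^{-1}\cdot t_2wt_2^{-1}\cdot t_3w^{-1}t_3^{-1}\big\rangle .
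\]
The map $t_1\mapsto1$, $t_2,t_3\mapsto x$ is a retraction onto $F(x,y)$, and the image of the surface group is nonabelian. Since the surface has Euler characteristic $-2$, the group $\Lambda$ is a limit group \cite[Section 6]{Sel01}. So it has strongly convergent permutation representations \cite{LM25}. They turn out to be atypical.

\begin{theorem}[A counterexample in genus zero]\label{thm:planar}
We have $|\Hom(\Lambda,S_N)|\ge p(N)\,(N!)^4$ and
\[
\P_\Lambda\big[\fix\phi_N(w)\le N/2\big]\le C/p(N).
\]
Consequently, $\phi_N$ does not converge strongly in the standard representation.
\end{theorem}

\begin{proof}
There are $N!\,p(N)$ commuting pairs $(x,y)$, and for these the $t_i$ are arbitrary. This gives the first bound.

The law of $\sigma=[x,y]$ has density $\zeta$ with respect to the uniform measure on $S_N$. Given $\sigma$, Frobenius' formula shows that the relation has $(N!)^2\sum_\lambda\chi_\lambda(\sigma)^4/d_\lambda^2$ solutions $(t_1,t_2,t_3)$. By \eqref{eq:zeta} and Lemma \ref{lem:characters}(2), the number of homomorphisms with $\fix\sigma\le N/2$ is at most
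\[
C\,(N!)^4\sum_\lambda e^{-2c\dep\lambda}\,\frac1{N!}\sum_{\sigma\in S_N}\chi_\lambda(\sigma)^2\le C\,(N!)^4 .
\]
This gives the second bound.

Put $z=\frac1l\sum_{i=1}^lx^iwx^{-i}$. With probability tending to one, the trace of $z$ in the standard representation is at least $N/2-1$, so its norm is at least $1/3$. The elements $x^iwx^{-i}$ freely generate a free group, so $\|\reg z\|\le2/\sqrt l$ by Haagerup's inequality. Take $l=100$.
\end{proof}

\begin{remark}
Take a finite quotient of $\Lambda$ in which $w$ is nontrivial. In the corresponding regular cover, all surfaces above the four-holed sphere have positive genus, by the Riemann--Hurwitz formula. By Remark \ref{rem:geometric}, the kernel is a tower. Thus strong convergence of the uniform model can fail for a torsion-free group and hold for one of its subgroups of finite index.
\end{remark}

\end{document}
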